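\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tor}{\mathbb{T}^{d-1}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\uin}{u_{\rm in}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bM}{\mathbb{M}}
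\newcommand{\bL}{\mathbb{L}}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\av}[1]{\langle #1 \rangle}

\title{On the failure of compensated compactness for\\ three--dimensional transonic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, in three and more dimensions, compactness of steady irrotational flows of a polytropic gas ends exactly at the speed of sound. Near any supersonic state there is a non--compact family of weak solutions that conserve \emph{every} entropy. Thus Morawetz's compactness theorem for plane transonic flow has no three--dimensional counterpart. Any smooth supersonic inflow datum is a uniform limit of ``wild'' data, each of which generates such a family.
\end{abstract}

\section{Introduction}
\label{i}

The method of compensated compactness \cite{Tar} rests on the expectation that a genuinely nonlinear system, supplemented by all of its entropies, does not support oscillations. This is true for scalar laws in any dimension, see Lions, Perthame, and Tadmor \cite{LPT}, and for pairs of conservation laws in one space dimension, see DiPerna \cite{DiP}. It fails for the multidimensional Euler system because shear waves are linearly degenerate. Irrotational flow has no shear waves and is therefore the natural test case. Morawetz \cite{Mor1}, \cite{Mor2} proved compactness for steady irrotational flow in the plane, subsonic or supersonic, and proposed it as the route to the existence of transonic flows. In three dimensions, compactness is known up to the speed of sound \cite{HWW}, \cite{CHW}. To our knowledge, it has remained open whether it persists beyond that speed. We prove that it does not.

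\subsection{Steady irrotational flow}

The velocity $u = u(x) \in \R^d$ of a steady irrotational flow satisfies
\begin{equation} \label{i1}
\Curl u = 0, \qquad \Div (\vr u) = 0.
\end{equation}
The sound speed $c$, the density $\vr$, and the pressure $p$ are given by Bernoulli's law,
\begin{equation} \label{i2}
c^2 = 1 - \frac{\gamma - 1}{2} |u|^2, \qquad \vr = c^{\frac{2}{\gamma - 1}}, \qquad p = \frac{\vr^\gamma}{\gamma} = \frac{\vr c^2}{\gamma}, \qquad \gamma > 1,
\end{equation}
as functions on the ball $\mathcal{B} = \{ |u|^2 < 2/(\gamma - 1) \}$. A velocity $u \in \mathcal{B}$ is \emph{supersonic} if $|u| > c(u)$.

\begin{Definition}[\bf Conservative solution] \label{iD1}
An \emph{entropy} is a smooth $\R^d$--valued map $Q$ on a connected open subset of $\mathcal{B}$ such that, for some scalar function $\lambda$,
\[
\Div Q(u) = \lambda(u) \Div (\vr u)
\]
for all smooth curl--free fields $u$ with values in that set.

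A measurable field $u$ whose essential range is a compact subset of $\mathcal{B}$ is a \emph{conservative solution} if $\Curl u = 0$ and $\Div Q(u) = 0$ in the sense of distributions for every entropy $Q$ whose domain contains that range.
\end{Definition}

A conservative solution satisfies any entropy inequality as an equality. The mass flux and the rows of the momentum flux,
\[
m(u) = \vr u, \qquad \Pi(u) = \vr u \otimes u + p \bI,
\]
are entropies. Hence a conservative solution solves both \eqref{i1} and the steady Euler system.

\subsection{Wild data, main results}

Write $x = (t, x')$ with $t = x_1$. System \eqref{i1} is hyperbolic with respect to $t$ as long as the velocity stays in
\[
\cS = \{ u \in \mathcal{B} \mid u_1 > c(u) \}.
\]
We consider it in the slab $\Omega_T = [0,T] \times \Tor$, $\mathbb{T} = \R / \mathbb{Z}$, with inflow data $u(0, \cdot) = \uin$. By \emph{smooth supersonic data} we mean $\uin \in C^\infty(\Tor; \cS)$ whose last $d-1$ components form a curl--free field on $\Tor$.

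\begin{Definition}[\bf Wild data] \label{iD2}
The datum $\uin$ is \emph{wild} if, for some $T > 0$, the conservative solutions $u \in C([0,T]; L^2(\Tor; \R^d))$ with $u(0,\cdot) = \uin$ have infinitely many different restrictions to $[0,\tau]$ for every $0 < \tau \leq T$.
\end{Definition}

Our main results are the following.

\begin{mdframed}
\begin{Theorem}[\bf Compactness ends at the speed of sound] \label{iT1}
Let $d \geq 3$, $\gamma > 1$. Let $D \subset \R^d$ be a bounded domain and $\mathcal{O}$ an open set with $\overline{\mathcal{O}} \subset \mathcal{B}$.

Then the set of conservative solutions in $D$ with values in $\mathcal{O}$ is precompact in $L^1(D; \R^d)$ if and only if $\mathcal{O}$ contains no supersonic velocity.
\end{Theorem}

\begin{Theorem}[\bf Density of wild data] \label{iT2}
Let $d \geq 3$, $\gamma > 1$. Let $\tu \in C^\infty(\Omega_T; \cS)$ solve \eqref{i1}, and let $\ep > 0$.

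Then there exist $\uin$ and conservative solutions $u^l \in C([0,T]; L^2(\Tor; \R^d))$, $l = 1,2,\dots$,
\[
u^l(0, \cdot) = \uin, \qquad \sup_{t \in [0,T]} \| u^l(t, \cdot) - \tu(t, \cdot) \|_{L^\infty(\Tor)} \leq \ep,
\]
such that no subsequence of $(u^l)$ converges in $L^1$ on any non--empty open subset of $\Omega_T$, or on any section $\{ t = \tau \}$, $0 < \tau \leq T$.

In particular, any smooth supersonic datum is a uniform limit of wild data.
\end{Theorem}
\end{mdframed}

The positive half of Theorem \ref{iT1} is due to Chen, Dafermos, Slemrod, and Wang \cite{CDSW} for $d=2$ and to Huang, Wang, and Wang \cite{HWW} in general, see also Chen, Huang, and Wang \cite{CHW}. The negative half is false for $d = 2$. There, a sequence of approximate solutions is precompact if its entropy productions are compact in $H^{-1}_{\rm loc}$, it stays away from stagnation and cavitation, and its flow angle is bounded, see \cite{Mor1}, \cite{Mor2} and Chen, Slemrod, and Wang \cite{CSW}. For constant $\tu$, our solutions stay in an arbitrarily small ball and all their entropy productions vanish.

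Density of wild data for the time dependent barotropic Euler system was shown by Chen, Vasseur, and Yu \cite{CVY1} under the total energy inequality, by Chiodaroli and Feireisl \cite{ChFe} under the local one, and recently by Boutros and Markfelder \cite{BoMa} under the local one and globally in time. These solutions are built from vortical oscillations, which \eqref{i1} forbids. In one space dimension, Chen, Vasseur, and Yu \cite{CVY2} obtained non--unique continuous solutions of certain genuinely nonlinear systems without an entropy inequality, and Krupa \cite{Kru} obtained examples that satisfy the inequality for one strictly convex entropy. We know of no earlier construction for a genuinely nonlinear system that respects all of its entropies.

The proof follows the strategy of \cite{ChFe}. We place a small reservoir of oscillation energy on top of a smooth solution, adjust its profile so that the additional local balance laws hold, and convert it into oscillations by convex integration. Here the oscillations must be Mach waves. A Mach wave of amplitude $\delta$ violates the momentum balance by $O(\delta^3)$ at each of its fronts. The main observation is that, for $d \geq 3$, this error can be passed to the part of the reservoir that has not been used yet. A related reabsorption of errors, without entropies, appears in \cite{CVY2}. The states to which this applies form a thin open set, of size $\delta^2$, $\delta^3$, or $\delta^4$ depending on the direction. Treating entropy fluxes as unknowns of the differential inclusion goes back to Kirchheim, M\"uller, and \v Sver\'ak \cite{KMS}. The iteration in Section \ref{a} is adapted from M\"uller and \v Sver\'ak \cite{MuSv} and De Lellis and Sz\'ekelyhidi \cite{DeSz}.

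\section{Convex integration ansatz}
\label{C}

From now on $d \geq 3$. By \eqref{i2} we have $m(u) = - \nabla_u p$, and therefore
\[
G(u) := Dm(u) = - D^2 p(u) = \vr \Big( \bI - \frac{u \otimes u}{c^2} \Big).
\]
The derivatives of $G$ are symmetric in all indices. For $u \in \cS$, the matrix $G(u)$ has signature $(-,+,\dots,+)$ and $G_{11}(u) < 0$.

\subsection{Local smooth solutions}

\begin{Proposition}[\bf Local existence] \label{CP1}
For any smooth supersonic datum there exist $T > 0$ and a solution $\tu \in C^\infty(\Omega_T; \cS)$ of \eqref{i1} attaining it.
\end{Proposition}

Indeed, for $u = \nabla \phi$ with $\phi$ the sum of a linear and a periodic function of $x'$, system \eqref{i1} becomes the strictly hyperbolic equation $G(\nabla \phi) : \nabla^2 \phi = 0$. Its local solvability is classical, see e.g. Taylor \cite[Chapter 16]{Tay}.

\subsection{Entropies}

For $b_0 \in \R$, $b \in \R^d$, put $Q = b_0 m(u) + \Pi(u) b$ and $\lambda = b_0 + b \cdot u$. Direct differentiation gives
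\begin{align}
\partial_j Q_i &= \lambda G_{ij} + m_i b_j - m_j b_i, \label{C1} \\
\xi \cdot D^2 Q [\zeta, \zeta] &= \lambda \, \xi \cdot D^2 m [\zeta, \zeta] + 2 (b \cdot \zeta) (\xi \cdot G \zeta) - (b \cdot \xi) (\zeta \cdot G \zeta) \label{C2}
\end{align}
for all $\xi, \zeta \in \R^d$. In particular, $Q$ is an entropy. There are essentially no others, cf. Elling \cite{Ell} for a related result on time dependent potential flow.

\begin{Lemma} \label{CL1}
A field $u$ with compact essential range in $\mathcal{B}$ is a conservative solution if and only if $\Curl u = 0$, $\Div m(u) = 0$, and $\Div \Pi(u) = 0$.
\end{Lemma}

\begin{proof}
Let $Q$ be any entropy. Inserting affine curl--free fields in Definition \ref{iD1} we get $DQ + DQ^T = 2 \lambda G$, so $\lambda$ is smooth. A symmetrized gradient $\epsilon$ satisfies
$\partial_{kl} \epsilon_{ij} + \partial_{ij} \epsilon_{kl} = \partial_{il} \epsilon_{jk} + \partial_{jk} \epsilon_{il}$.
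For $\epsilon = \lambda G$, the terms containing derivatives of $G$ cancel by symmetry, and we are left with
\[
G_{ij} \partial_{kl} \lambda + G_{kl} \partial_{ij} \lambda = G_{jk} \partial_{il} \lambda + G_{il} \partial_{jk} \lambda.
\]
Off the sonic sphere we contract with $(G^{-1})_{kl}$ and obtain $(d-2) D^2 \lambda + (G^{-1} : D^2 \lambda) G = 0$. A second contraction gives $G^{-1} : D^2 \lambda = 0$. Thus $D^2 \lambda = 0$, by continuity everywhere, and $\lambda = b_0 + b \cdot u$. By \eqref{C1}, the map $Q - b_0 m - \Pi b$ has a skew--symmetric gradient. It is therefore affine with a skew--symmetric linear part, and its composition with a curl--free field is divergence free.
\end{proof}

\subsection{Relaxed system}

We now regard $z = (u, m, \Pi) \in \mathcal{Z} = \R^d \times \R^d \times \R^{d \times d}_{\rm sym}$ as independent variables, and set
\[
Z(u) = (u, m(u), \Pi(u)), \qquad K = Z(\cS).
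\]
In view of Lemma \ref{CL1}, we seek solutions of the linear system
\begin{equation} \label{C3}
\Curl u = 0, \qquad \Div m = 0, \qquad \Div \Pi = 0
\end{equation}
with values in $K$. Put $\cR_\xi z = (m \cdot \xi, \Pi \xi) \in \R^{1+d}$. The amplitudes of plane waves that oscillate in $x'$ form the cone
\[
\Lambda = \{ z \in \mathcal{Z} \mid u \in \R \xi \ \mbox{and}\ \cR_\xi z = 0 \ \mbox{for some}\ \xi = (\xi_1, \xi') \ \mbox{with}\ \xi' \ne 0 \}.
\]

Let $\cN$ be the space of functions on $\mathcal{Z}$ spanned by $1$, $m \cdot u$, and the components of $z$ and of $\Pi u$. These are the quantities covered by the div--curl lemma. Each $\Psi \in \cN$ is affine in the directions of $\Lambda$ and of the subspace $\mathcal{D} = \{ z \mid u = 0 \}$. We call $\Psi \circ Z$ the \emph{restriction} of $\Psi$. On $K$ we have
\[
p = \frac{\tr \Pi - m \cdot u}{d}, \quad \vr = \gamma p + \frac{\gamma - 1}{2} m \cdot u, \quad
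\vr u \otimes u = \Pi - p \bI, \quad \frac{\gamma + 1}{2} \vr |u|^2 u = \gamma \Pi u - m.
\]
Consequently, all components of
\begin{equation} \label{C4}
1, \quad u, \quad \vr, \quad \vr u, \quad \vr u \otimes u, \quad \vr |u|^2 u
\end{equation}
are restrictions of elements of $\cN$.

\subsection{Coordinates in the state space}

Fix $v \in \cS$. For $a = u - v$ we set
\[
\alpha = \frac{v \cdot a}{c(v)^2}, \qquad \eta = \frac{|a|^2}{2 c(v)^2}, \qquad \sigma = \alpha + \eta = \frac{|u|^2 - |v|^2}{2 c(v)^2}.
\]
Let $\beta \in \R^{d-1}$ be the coordinates of the projection of $a$ onto $v^\perp$, divided by $c(v) (1 - c(v)^2/|v|^2)^{1/2}$. They are taken in an orthonormal basis depending smoothly on $v$, which exists as $v_1 > 0$. Then $(\alpha, \beta)$ are linear coordinates of $a$, and
\begin{equation} \label{C5}
\frac{a \cdot G(v) a}{\vr(v) c(v)^2} = 2 \eta - \alpha^2 = \Big( 1 - \frac{c(v)^2}{|v|^2} \Big) \big( |\beta|^2 - \alpha^2 \big).
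\end{equation}
For $n \in S^{d-2}$, let $\xi(v,n)$ be the vector with $(\alpha, \beta) = (1,n)$. These vectors generate the characteristic cone $\xi \cdot G(v) \xi = 0$. They satisfy $\eta = \frac12$, and $\xi' \neq 0$ because $G_{11} < 0$.

Next, let $\hat\vr = \vr(u)/\vr(v)$. By \eqref{i2},
\begin{gather}
\frac{1}{\hat\vr} = \big( 1 - (\gamma - 1) \sigma \big)^{-\frac{1}{\gamma - 1}} = 1 + \sigma + \Theta(\sigma), \qquad
\Theta(\sigma) = \mu_2 \sigma^2 + \mu_3 \sigma^3 + \mu_4 \sigma^4 + O(\sigma^5), \label{C6} \\
\mu_2 = \frac{\gamma}{2}, \qquad \mu_3 = \frac{\gamma (2 \gamma - 1)}{6}, \qquad \mu_4 = \frac{\gamma (2\gamma - 1)(3 \gamma - 2)}{24}. \nonumber
\end{gather}
Inserting $\sigma = \alpha + \eta$ we find
\[
P := \Big( 1 - \frac{\mu_3}{\mu_2} \alpha \Big) \Theta(\sigma) - \mu_2 (\alpha^2 + 2 \alpha \eta)
= \mu_2 \eta^2 + \mu_3 \alpha^2 \eta + \Big( \mu_4 - \frac{\mu_3^2}{\mu_2} \Big) \alpha^4 + O(|a|^5).
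\]
The value of the quartic term at $a = \xi(v,n)$ is
\[
\mu = \frac{\mu_2}{4} + \frac{\mu_3}{2} + \mu_4 - \frac{\mu_3^2}{\mu_2} = \frac{\gamma (\gamma + 1)(2 \gamma + 5)}{72} > 0.
\]
Since $\hat\vr \, \Theta = 1 - \hat\vr (1 + \sigma)$, the three functions
\begin{equation} \label{C7}
\hat\vr \, (\alpha \beta, \beta \otimes \beta) \in \bY := \R^{d-1} \times \R^{(d-1) \times (d-1)}_{\rm sym}, \qquad
2 \hat\vr \, \eta \, (\alpha, \beta) \in \R^d, \qquad \frac{\hat\vr P}{\mu} \in \R
\end{equation}
are linear combinations of the functions \eqref{C4}, with coefficients smooth in $v$. Together they form the restriction of a map
\[
\bW_v : \mathcal{Z} \to \bY \times \R^d \times \R
\]
with components in $\cN$, depending smoothly on $v$. The functions \eqref{C7} vanish at $a = 0$ to orders $2$, $3$, $4$. Their leading terms, evaluated at $a = \xi(v,n)$, are
\begin{equation} \label{C8}
Y(n) = (n, n \otimes n), \qquad F(n) = (1,n), \qquad 1.
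\end{equation}
The vectors $Y(n)$, $n \in S^{d-2}$, span $\bY$.

For a state $z$ with velocity $u \in \cS$ we define its \emph{defect} $w(z) = \bW_u(z)$. We label its three components by the letters $y$, $f$, $h$.

\begin{Lemma}[\bf Coordinates] \label{CL2}
There are linear isomorphisms $\bM(u) : \bY \times \R^d \times \R \to \mathcal{D}$, smooth in $u \in \cS$, such that $z = Z(u) + \bM(u) w(z)$. Moreover,
\begin{align}
\bM(u) (Y(n), 0, 0) &= \tfrac12 D^2 Z(u) [\xi, \xi], \qquad \xi = \xi(u,n), \label{C9} \\
\bW_v(z) &= \bW_v(Z(u)) + \bL(v,u) w(z), \label{C10}
\end{align}
where $\bL$ is smooth, $\bL(v,v) = \bI$, and the block of $\bL$ that maps the $y$--component to the $h$--component satisfies $\bL_{hy}(v,u) = O(|u - v|^2)$.
\end{Lemma}

\begin{proof}
The functions
\[
\Psi_0 = (m - m(v)) \cdot a, \qquad \Psi_1 = (\Pi - \Pi(v)) a - \Psi_0 v
\]
have components in $\cN$. Their restrictions are $a \cdot G(v) a + O(|a|^3)$ and
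\[
\big( m(u) \cdot a + p(u) - p(v) \big) a = \tfrac12 (a \cdot G(v) a) \, a + O(|a|^4).
\]
Consider the leading terms of the restrictions of the components of $1$, $a$, $\Psi_0$, $\Psi_1$, $\bW_v$. Those of degree two are linearly independent by \eqref{C5}. Those of degree three are linearly independent because $\eta > 0$ on the characteristic cone away from the origin, and this cone spans $\R^d$. There is one of degree four, and it is not zero. We have thus found $2 + 3d + d(d+1)/2$ independent elements of $\cN$, and they form a basis.

The map $\zeta \mapsto \bW_v(Z(v) + \zeta)$ is linear on $\mathcal{D}$. If $\zeta$ is in its kernel, all elements of the basis take the same value at $Z(v) + \zeta$ and at $Z(v)$, whence $\zeta = 0$. The dimensions agree, so the map is invertible. Its inverse is $\bM(v)$, and \eqref{C10} holds with $\bL(v,u) = D \bW_v(Z(u)) \bM(u)$.

By \eqref{C1}, $DZ(u) \xi \in \Lambda$ for $\xi = \xi(u,n)$. As $\bW_v$ is affine in this direction,
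\[
D^2 (\bW_v \circ Z)(u) [\xi, \xi] = D \bW_v (Z(u)) \, D^2 Z(u) [\xi, \xi].
\]
For $v = u$, this and \eqref{C8} yield \eqref{C9}. For general $v$, it shows that $\bL_{hy}(v,u) Y(n)$ is a second derivative, at $u$, of a function vanishing to fourth order at $v$.
\end{proof}

We shall use the linear form on $\bY$, smooth in $(v,n)$,
\[
B(v,n) = \lim_{s \to 0} s^{-2} \, \bL_{hy} \big( v, v + s \xi(v,n) \big).
\]

\section{Splitting into Mach waves}
\label{s}

\subsection{Jump conditions}

Let $\xi = \xi(v,n)$. Along the line $u = v + s \xi$ we have $\sigma = s + s^2/2$ and $\xi \cdot u = c(v)^2 (1 + s)$. By \eqref{C6},
$\xi \cdot m(u) = \vr(v) c(v)^2 \big( 1 - \frac{\gamma + 1}{2} s^2 + O(s^3) \big)$.
This expresses genuine nonlinearity:
\begin{equation} \label{s1}
\Gamma := \xi \cdot D^2 m(v) [\xi, \xi] = - (\gamma + 1) \vr(v) c(v)^2 \neq 0.
\end{equation}
The next lemma says that any error in the jump conditions across a Mach front can be compensated by a jump of the $y$--component of the defect. It is false for $d = 2$.

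\begin{Lemma} \label{sL1}
For $v \in \cS$ and $\xi = \xi(v,n)$, the map $\bY \ni y \mapsto \cR_\xi \bM(v) (y,0,0) \in \R^{1+d}$ is onto.
\end{Lemma}

\begin{proof}
Let $(b_0, b)$ be orthogonal to its range. By \eqref{C9} and \eqref{C2},
\[
(b_0 + b \cdot v) \, \xi \cdot D^2 m(v) [\zeta, \zeta] + 2 (b \cdot \zeta)(\xi \cdot G(v) \zeta) = 0
\quad \mbox{for all}\ \zeta = \xi(v, \bar n), \ \bar n \in S^{d-2}.
\]
The choice $\bar n = n$ and \eqref{s1} give $b_0 + b \cdot v = 0$. By \eqref{C5}, $\xi \cdot G(v) \zeta$ is a positive multiple of $n \cdot \bar n - 1$. Hence $b \cdot \xi(v, \bar n) = 0$ for all $\bar n \neq n$. These vectors span $\R^d$ since $d \geq 3$. Thus $b = 0$ and $b_0 = 0$.
\end{proof}

\subsection{A single wave}

For $\delta > 0$ we introduce the scaled coordinates
\[
Z_\delta(u; y,f,h) = Z(u) + \bM(u) (\delta^2 y, \delta^3 f, \delta^4 h).
\]

\begin{Lemma}[\bf One Mach wave] \label{sL2}
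Let $u \in \cS$, $(y,f,h) \in \bY \times \R^d \times \R$, $n \in S^{d-2}$, $e > 0$, and $g \in \R$ range over compact sets.

Then, for all sufficiently small $\delta$, the state $z = Z_\delta(u;y,f,h)$ lies on a segment $[z^-, z^+]$ with $z^+ - z^- \in \Lambda$ and $z^\pm = Z_\delta(u^\pm; y^\pm, f^\pm, h^\pm)$, where
\begin{equation} \label{s2}
\begin{gathered}
u^\pm = u + O(\delta), \qquad y^\pm = y - e Y(n) + O(\delta), \qquad f^\pm = f - g F(n) + O(\delta), \\
h^\pm = h - e^2 - \frac{g^2}{e} - e B(u,n) \big( y - e Y(n) \big) + O(\delta).
\end{gathered}
\end{equation}
The threshold for $\delta$ and the error terms are uniform in the parameters.
\end{Lemma}

\begin{proof}
Let $s^- < 0 < s^+$ be the roots of $s^2 = (g/e) s + e$. Let $\theta^\pm > 0$ be determined by $\theta^+ + \theta^- = 1$, $\theta^+ s^+ + \theta^- s^- = 0$. We write $\av{X} = \theta^+ X^+ + \theta^- X^-$ and $[X] = X^+ - X^-$. Then
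\begin{equation} \label{s3}
\av{s} = 0, \qquad \av{s^2} = e, \qquad \av{s^3} = g, \qquad \av{s^4} = e^2 + g^2/e.
\end{equation}

\emph{Step 1: The velocities.} With $\xi = \xi(u,n)$, $G = G(u)$, and $\bar s = \delta (s^+ + s^-)/2$, put
\[
\xi_\delta = \xi - \frac{\Gamma \bar s}{2 |G \xi|^2} G \xi, \qquad u^\pm = u + \delta s^\pm \xi_\delta.
\]
For $s = O(\delta)$ we have
\[
q(s) := \xi_\delta \cdot G(u + s \xi_\delta) \xi_\delta = \Gamma (s - \bar s) + O(\delta^2).
\]
Write $Z^\pm = Z(u^\pm)$. By \eqref{C1}, and because $\bar s$ is the midpoint of the interval of integration,
\begin{equation} \label{s4}
\cR_{\xi_\delta} [Z] = \int_{\delta s^-}^{\delta s^+} (1, u + s \xi_\delta) \, q(s) \dd s = O(\delta^3).
\end{equation}

\emph{Step 2: The defects.} With $\bM^\pm = \bM(u^\pm)$, we look for
\[
z^\pm = Z^\pm + \bM^\pm w^\pm, \qquad w^\pm = \bar w \pm \theta^\mp \tilde w, \qquad \tilde w = (\tilde y, 0, 0),
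\]
where $\tilde y$ is orthogonal to the kernel of the map in Lemma \ref{sL1}. The conditions $\theta^+ z^+ + \theta^- z^- = z$ and $\cR_{\xi_\delta} (z^+ - z^-) = 0$ form the linear system
\begin{align}
\av{\bM} \bar w + \theta^+ \theta^- [\bM] \tilde w &= z - \av{Z}, \label{s5} \\
\cR_{\xi_\delta} [\bM] \bar w + \cR_{\xi_\delta} (\theta^- \bM^+ + \theta^+ \bM^-) \tilde w &= - \cR_{\xi_\delta} [Z]. \label{s6}
\end{align}
The right--hand side of \eqref{s5} belongs to $\mathcal{D}$ and is $O(\delta^2)$, as $\av{s} = 0$. The operator on the left differs by $O(\delta)$ from
$(\bar w, \tilde y) \mapsto (\bM(u) \bar w, \cR_\xi \bM(u) \tilde w)$.
The latter has a uniformly bounded inverse by Lemmas \ref{CL2}, \ref{sL1} and compactness. Hence there is a solution of size $O(\delta^2)$, and \eqref{s4}, \eqref{s6} improve this to
\[
\bar w = O(\delta^2), \qquad \tilde w = O(\delta^3).
\]
Since $u^+ - u^-$ is parallel to $\xi_\delta$, and $\xi_\delta' \neq 0$ for small $\delta$, we have $z^+ - z^- \in \Lambda$.

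\emph{Step 3: The asymptotics.} The map $\bW_u$ is affine on $[z^-, z^+]$. With $\bL^\pm = \bL(u, u^\pm)$, relation \eqref{C10} gives
\[
(\delta^2 y, \delta^3 f, \delta^4 h) = \av{\bW_u(Z)} + \av{\bL} \bar w + \theta^+ \theta^- [\bL] \tilde w.
\]
By Lemma \ref{CL2} and \eqref{s3},
\[
\av{\bL} = \bI + O(\delta^2), \quad [\bL] = O(\delta), \quad \av{\bL_{hy}} = \delta^2 e B(u,n) + O(\delta^3), \quad [\bL_{hy}] = O(\delta^2).
\]
Write $\bar w = (\bar y, \bar f, \bar h)$. Evaluating $\av{\bW_u(Z)}$ by \eqref{C8} and \eqref{s3}, we obtain
\begin{align*}
\delta^2 y &= \delta^2 e Y(n) + \bar y + O(\delta^3), \\
\delta^3 f &= \delta^3 g F(n) + \bar f + O(\delta^4), \\
\delta^4 h &= \delta^4 (e^2 + g^2/e) + \bar h + \delta^2 e B(u,n) \bar y + O \big( \delta^2 |\bar f| + \delta^2 |\bar h| + \delta^5 \big).
\end{align*}
Thus $\bar f = O(\delta^3)$, $\bar h = O(\delta^4)$, and \eqref{s2} follows.
\end{proof}

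\subsection{Reduction of the defect}

For $U \subset \mathcal{Z}$, put $U^{(0)} = U$. Let $U^{(i+1)}$ be the union of all segments $[z^-, z^+]$ with $z^\pm \in U^{(i)}$, $z^+ - z^- \in \Lambda$. The \emph{lamination hull} of $U$ is the increasing union $U^{\rm lc} = \bigcup_i U^{(i)}$.

Let $\mathcal{C} \subset \bY$ be the interior of the convex cone generated by the vectors $Y(n)$. Given a non--empty bounded open set $\mathcal{Y}$ with $\overline{\mathcal{Y}} \subset \mathcal{C}$ and a number $H > 0$, we define
\begin{equation} \label{s7}
\cV_\delta = \big\{ Z_\delta(u;y,f,h) \ \big| \ u \in \cS, \ y \in \mathcal{Y}, \ |f| < 1, \ H < h < 3H \big\}.
\end{equation}
By Lemma \ref{CL2}, this set is open in $\mathcal{Z}$.

\begin{Proposition}[\bf Passing to a smaller scale] \label{sP1}
Let $\mathcal{Y}$ be as above and let $\cS_0 \subset \cS$ be compact.

Then there exist $\kappa \in (0, \frac12]$ and $H_0 > 0$ with the following property. For any $H \geq H_0$ there are $C_0, \delta_0 > 0$ such that every $z \in \cV_\delta$ with $\delta < \delta_0$ and velocity $u \in \cS_0$ belongs to
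\[
\big\{ \hat z \in \cV_{\kappa \delta} \ \big| \ |\hat u - u| \leq C_0 \delta \big\}^{\rm lc}.
\]
\end{Proposition}

\begin{proof}
Fix $y_* \in \mathcal{Y}$ and $\kappa \leq \frac12$ so small that $\overline{\mathcal{Y}} - \kappa^2 y_* \subset \mathcal{C}$. Each point of $\mathcal{C}$ is interior to a cone generated by finitely many $Y(n)$. By compactness, one family $n_1, \dots, n_I$ serves all of $\overline{\mathcal{Y}} - \kappa^2 y_*$. Listing one direction twice, we may suppose $n_1 = n_2$.

Let $z = Z_\delta(u;y,f,h)$. With a constant $C$ depending only on $\mathcal{Y}$ and the above choices, we can write
\[
y - \kappa^2 y_* = \sum_{i=1}^I e_i Y(n_i), \quad \frac1C \leq e_i \leq C, \qquad f = \sum_{i=1}^I g_i F(n_i), \quad |g_i| \leq C.
\]
For the lower bound on $e_i$, subtract a small fixed multiple of $\sum_i Y(n_i)$ before decomposing. For the upper bound, take the trace of the matrix component. The second decomposition is possible because the $Y(n_i)$ span $\bY$, and $F(n)$ is the image of $Y(n)$ under a linear surjection.

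The second decomposition remains valid if $(g_1, g_2)$ is replaced by $(g_1 + \tau, g_2 - \tau)$. After this replacement, put
\[
\Phi(\tau) = \sum_{i=1}^I \Big( e_i^2 + \frac{g_i^2}{e_i} + e_i B(u, n_i) \Big( y - \sum_{l \leq i} e_l Y(n_l) \Big) \Big).
\]
We choose $H_0$, independent of $z$ and $H$, so that $|\Phi(0)| \leq H_0/2$. Moreover, $\Phi(\tau) \to \infty$ as $\tau \to \infty$, uniformly in $z$. If $H \geq H_0$, then $H_0/2 \leq h - 2 \kappa^4 H \leq 3H$. So there is $\tau$, bounded in terms of $H$, with $\Phi(\tau) = h - 2 \kappa^4 H$.

Apply Lemma \ref{sL2} to $z$ with the parameters $(n_1, e_1, g_1)$, then to both endpoints with $(n_2, e_2, g_2)$, and so on. For small $\delta$ all parameters remain in fixed compact sets. After $I$ steps, $z$ lies in the lamination hull of $2^I$ states of the form
\[
Z_\delta \big( u + O(\delta); \ \kappa^2 y_* + O(\delta), \ O(\delta), \ 2 \kappa^4 H + O(\delta) \big)
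= Z_{\kappa \delta} \big( u + O(\delta); \ y_* + O(\delta), \ O(\delta), \ 2H + O(\delta) \big).
\]
They belong to $\cV_{\kappa \delta}$ if $\delta$ is small.
\end{proof}

\section{Application of convex integration}
\label{a}

\subsection{Subsolutions}
\label{as}

Let $\tu$ be as in Theorem \ref{iT2}. For $x \in \Omega_T$ and $v = \tu(x)$, consider the linear function
\[
\Psi_x(z) = |v|^2 \, m \cdot v - v \cdot \Pi v
\]
and its restriction $\psi_x = \Psi_x \circ Z$. By \eqref{C2},
\[
D^2 \psi_x(v) [\zeta, \zeta] = \vr(v) \Big( |v|^2 |\zeta|^2 + \Big( \frac{|v|^2}{c(v)^2} - 2 \Big) (v \cdot \zeta)^2 \Big),
\]
which is positive definite as $|v| > c(v)$. Decreasing $\ep$, we may therefore assume:
\begin{itemize}
\item the closed $2\ep$--neighbourhood $\cS_0$ of $\tu(\Omega_T)$ is contained in $\cS$;
\item $\psi_x$ is uniformly convex on the ball $|u - \tu(x)| \leq 2 \ep$, uniformly in $x$.
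\end{itemize}

Let $\mathcal{Y}$ and $H \geq H_0$ be as in Proposition \ref{sP1}. They will be chosen in Section \ref{e}. For $\delta < \min \{ \delta_0, \ep/(4 C_0) \}$ and $j = 0,1,\dots$, put
\[
U_j(x) = \big\{ z \in \cV_{\kappa^j \delta} \ \big| \ |u - \tu(x)| < (1 - 2^{-j-1}) \ep \big\}, \qquad U(x) = \bigcup_j U_j(x)^{\rm lc}.
\]
These sets have the following properties.
\begin{itemize}
\item By Proposition \ref{sP1}, $U_j(x)^{\rm lc} \subset U_{j+1}(x)^{\rm lc}$.
\item The graphs $\{ (x,z) \mid z \in U_j(x)^{(i)} \}$ are open in $\Omega_T \times \mathcal{Z}$. This follows by induction on $i$, since segments can be translated.
\item The sets $U(x)$ are uniformly bounded, and $|u - \tu(x)| < \ep$ on $U(x)$. On $U_j(x)$, the distance to the compact set $K_0 = Z(\cS_0)$ is $O(\kappa^{2j})$.
\item If $\delta$ is small enough, then
\begin{equation} \label{a1}
U(x) \cap K = \emptyset \quad \mbox{for all}\ x \in \Omega_T.
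\end{equation}
\end{itemize}
To see \eqref{a1}, note that the function $\Psi_x(z) - \psi_x(u) = \Psi_x(\bM(u) w(z))$ is concave for $|u - \tu(x)| < \ep$ and vanishes on $K$. By \eqref{C9},
$\Psi_x(\bM(u)(Y(n),0,0)) = \frac12 D^2 \psi_x(u)[\xi, \xi] > 0$.
Hence $\Psi_x(\bM(u)(y,0,0))$ is bounded below by a positive constant for $y \in \overline{\mathcal{Y}}$. On $U_j(x)$ this term carries the factor $(\kappa^j \delta)^2$, while the others are $O((\kappa^j \delta)^3)$. So the function is positive on all $U_j(x)$, and by concavity on $U(x)$.

A \emph{subsolution} in a relatively open set $O \subset \Omega_T$ is a solution $z \in C^\infty(O; \mathcal{Z})$ of \eqref{C3} such that $z(x) \in U(x)$ for all $x \in O$. We write $E_t = \{ x' \mid (t,x') \in E \}$ and
\[
\| z \|_* = \sup_{t \in [0,T]} \| z(t, \cdot) \|_{H^{-1}(\Tor)}.
\]
On uniformly bounded fields, this norm induces the topology of $C_{\rm weak}([0,T]; L^2)$.

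\subsection{Oscillatory lemma}

\begin{Lemma} \label{aL1}
Let $z$ be a subsolution in $O$, let $E \subset O$ be compact, and let $\nu > 0$.

Then there is $\zeta \in C^\infty_c(O; \mathcal{Z})$ such that $z + \zeta$ is a subsolution in $O$, and
\[
\| \zeta \|_* \leq \nu, \qquad \sup_{t \in [0,T]} \int_{E_t} \dist (z + \zeta, K_0) \dd x' \leq \nu.
\]
\end{Lemma}

\begin{proof}
By compactness, for any large $j$ there is $i \geq 1$ such that $z(x) \in U_j(x)^{(i)}$ on $E$. It suffices to show that $i$ can be lowered by one, by means of a perturbation with arbitrarily small $\| \zeta \|_*$, on a compact set $E' \subset E$ with arbitrarily small $\sup_t |E_t \setminus E'_t|$. After $i$ such steps the values lie in $U_j(x)$ outside a small part of each section.

For $x_0 \in E$ there are $\bar z = (\bar u, \bar m, \bar \Pi) \in \Lambda$, possibly zero, and $\theta \in (0,1)$ such that
\begin{equation} \label{a2}
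z(x) - \theta \bar z, \quad z(x) + (1 - \theta) \bar z \ \in \ U_j(x)^{(i-1)}
\end{equation}
for $x = x_0$, and hence for $x$ in a neighbourhood of $x_0$ in $O$. Tile $\R \times \Tor$ by cells that are cubes of side $\ell$, $1/\ell \in \mathbb{N}$, in the coordinates $(t + x_2, x_2, \dots, x_d)$. For small $\ell$, the part in $\Omega_T$ of each closed cell meeting $E$ lies in one of these neighbourhoods. On each such cell we proceed as follows.

Let $\nu' > 0$. Let $\chi$ be a smooth function with compact support in the open cell, $0 \leq \chi \leq 1$, equal to $1$ on the concentric closed cell of side $(1 - \nu') \ell$. Let $\vartheta$ be smooth and $1$--periodic with $-\theta \leq \vartheta'' \leq 1 - \theta$, where $\vartheta''$ takes one of the two extreme values outside open intervals of total length $\nu'$ in each period. Let $\xi$, $|\xi| = 1$, be associated to $\bar z$ by the definition of $\Lambda$. Put
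\[
\varphi_1 = N^{-1} \chi \, \vartheta'(N \xi \cdot x), \qquad \varphi_2 = N^{-2} \chi \, \vartheta (N \xi \cdot x),
\]
and define $\zeta = (\zeta_u, \zeta_m, \zeta_\Pi)$ by
\begin{gather*}
\zeta_u = (\bar u \cdot \xi) \nabla \varphi_1, \qquad \zeta_m = \bar m \, \partial_\xi \varphi_1 - (\bar m \cdot \nabla \varphi_1) \, \xi, \\
\zeta_\Pi = \bar \Pi \, \partial_\xi^2 \varphi_2 - \xi \otimes \bar \Pi \nabla \partial_\xi \varphi_2 - \bar \Pi \nabla \partial_\xi \varphi_2 \otimes \xi + (\bar \Pi : \nabla^2 \varphi_2) \, \xi \otimes \xi.
\end{gather*}
This field solves \eqref{C3} identically. As $\bar z \in \Lambda$,
\[
\zeta = \chi \, \vartheta''(N \xi \cdot x) \, \bar z + O(1/N) \quad \mbox{uniformly}.
\]
By \eqref{a2} and openness of the graphs, $z + \zeta$ is a subsolution for large $N$. It takes values in $U_j(x)^{(i-1)}$ at the points of the smaller cell where $\vartheta''(N \xi \cdot x)$ is extreme. Let $E'$ consist of all such points of $E$.

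Because the tiling is slanted, the smaller cells cover each section $\{ t = {\rm const} \}$ up to measure $d \nu'$. Because $\xi' \neq 0$, the phases oscillate on each section. Thus $\| \zeta \|_* \to 0$ and $\sup_t |E_t \setminus E'_t| \leq (d+1) \nu' + o(1)$ as $N \to \infty$.
\end{proof}

\subsection{First existence result}

\begin{Proposition} \label{aP1}
Let $z \in C_{\rm weak}([0,T]; L^2)$ be a bounded solution of \eqref{C3} that is a subsolution in $O$. Let $E_j \subset O_j \subset O$, $j \geq 1$, with $E_j$ compact and $O_j$ relatively open, and let $\nu > 0$.

Then there are $\zeta_j \in C^\infty_c(O_j; \mathcal{Z})$ such that the series $z^* = z + \sum_j \zeta_j$ has the following properties:
\begin{itemize}
\item its partial sums are subsolutions in $O$, and they converge in $L^2(\Tor)$ for every $t$;
\item $z^* \in C_{\rm weak}([0,T]; L^2)$ is a bounded solution of \eqref{C3}, and $\| z^* - z \|_* \leq \nu$;
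\item for every $t$, we have $z^*(t,x') \in K_0$ for a.a. $x'$ such that $(t,x') \in E_j$ for all large $j$.
\end{itemize}
\end{Proposition}

\begin{proof}
We choose $\zeta_j$ inductively by Lemma \ref{aL1}, applied in $O_j$, so that $\| \zeta_j \|_* \leq 2^{-j} \nu$ and, for all $t$,
\[
\int_{(E_j)_t} \dist \Big( z + \sum_{i \leq j} \zeta_i, K_0 \Big) \dd x' \leq 2^{-j}, \qquad
\Big| \int_{\Tor} \zeta_i \cdot \zeta_j \dd x' \Big| \leq 2^{-i-j} \ \mbox{for}\ i < j.
\]
The last condition holds once $\| \zeta_j \|_*$ is small, as the $\zeta_i$ are smooth. The partial sums are uniformly bounded, so this almost orthogonality gives $\sum_j \| \zeta_j(t, \cdot) \|^2_{L^2} < \infty$, and then convergence in $L^2$, for every $t$. The series also converges in the norm $\| \cdot \|_*$. All assertions follow by passing to the limit.
\end{proof}

\subsection{Second existence result}

\begin{Theorem}[\bf Solutions with common inflow data] \label{aT1}
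Let the parameters be as in Section \ref{as}, and suppose there is a subsolution $z$ in the whole slab $\Omega_T$.

Then there exist $\uin$ and a sequence $(u^l)$ with the properties stated in Theorem \ref{iT2}.
\end{Theorem}

\begin{proof}
We first construct the data. Apply Proposition \ref{aP1} to $z$ with $O = \Omega_T$, $E_j = \{ t = 0 \}$, $O_j = \{ t < 2^{-j} \}$, and call the result $z^0$. The series is locally finite for $t > 0$, so $z^0$ is a subsolution there. At $t = 0$ we have $z^0(0, \cdot) = Z(\uin)$ for some $\uin$.

Next, apply Proposition \ref{aP1} to $z^0$ with $O = O_j = \{ t > 0 \}$, $E_j = \{ t \geq 2^{-j} T \}$, and $\nu = 1/l$. The result is of the form $Z(u^l)$ on every section, with $u^l(0, \cdot) = \uin$ and $|u^l - \tu| \leq \ep$. By Lemma \ref{CL1}, $u^l$ is a conservative solution.

To check strong continuity, write $u = u^l$, fix $t_0$, and let $x = (t_0, x')$. For $t$ close to $t_0$, uniform convexity of $\psi_x$ yields
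\[
\| u(t) - u(t_0) \|_{L^2}^2 \leq C \int_{\Tor} \Big( \Psi_x \big( Z(u(t)) - Z(u(t_0)) \big) - D \psi_x(u(t_0)) \big( u(t) - u(t_0) \big) \Big) \dd x'.
\]
The right--hand side tends to zero as $t \to t_0$, because $Z(u)$ is weakly continuous.

Finally, $Z(u^l) \to z^0$ in $C_{\rm weak}([0,T]; L^2)$. If a subsequence of $(u^l)$ converged strongly on an open set or on a section $\{ t = \tau \}$, $\tau > 0$, then $z^0$ would take values in $K$ there. This contradicts \eqref{a1}.
\end{proof}

\section{Adjusting the wave profile}
\label{e}

It remains to find a subsolution close to $Z(\tu)$. In \cite{ChFe}, a rapidly decreasing function of time absorbs the error in the energy inequality. Here all balance laws must hold as equalities, so the reservoir has to be transported along the rays of $\tu$. We use the conservation of wave action, see Whitham \cite{Whi}.

\begin{Lemma} \label{eL1}
There are smooth solutions of \eqref{C3} in $\Omega_T$ of the form
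\[
z_i = DZ(\tu) \nabla \phi_i + \bM(\tu) w_i, \quad i = 1,2, \qquad w_1 = (y_1, 0, 0), \quad w_2 = (y_2, 0, 1),
\]
such that $y_1(x) \in \mathcal{C}$ for all $x \in \Omega_T$.
\end{Lemma}

\begin{proof}
Write $\bM(\tu) w = (0, J, \tu \otimes J + r)$, where the divergence of a matrix acts on its second index. Linearizing the identity $\Div \Pi(u) = u \Div m(u)$ at the solution $\tu$, we see that $DZ(\tu) \nabla \phi + \bM(\tu) w$ solves \eqref{C3} provided
\begin{equation} \label{e1}
\Div (G(\tu) \nabla \phi) = - \Div J, \qquad \mathcal{E}(w) := \Div r + (J \cdot \nabla) \tu = 0.
\end{equation}
The first equation is linear and strictly hyperbolic with smooth coefficients. It has a smooth solution in $\Omega_T$ for any smooth $J$, so only the second equation needs attention.

For $k \in \R^{d-1} \setminus \{ 0 \}$, there is exactly one vector $\zeta = (\omega(x,k), k)$ with $\zeta \cdot G(\tu) \zeta = 0$ and $(G(\tu) \zeta)_1 > 0$. The function $\omega$ is smooth and positively $1$--homogeneous in $k$. The vectors $\zeta$ with $|k| = 1$ meet all lines of the characteristic cone. Given a smooth source $\Sigma(x,k)$, let $A(x,k)$ solve the linear transport equation
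\begin{equation} \label{e2}
\partial_t A - \nabla_k \omega \cdot \nabla_{x'} A + \nabla_{x'} \omega \cdot \nabla_k A = \Sigma.
\end{equation}
We take $\Sigma$ and $A|_{t=0}$ smooth and compactly supported in $\{ k \neq 0 \}$. The same is then true of $A$, since $|\dot k| \leq C |k|$ along the characteristics. By \eqref{C9}, the formula
\begin{equation} \label{e3}
\bM(\tu)(y,0,0) = \int \frac12 D^2 Z(\tu) [\zeta, \zeta] \, \frac{A}{(G \zeta)_1} \dd k
\end{equation}
defines a smooth function $y : \Omega_T \to \bY$.

For the state $\frac12 D^2 Z(\tu) [\zeta, \zeta]$ we have $J = \frac12 D^2 m(\tu) [\zeta, \zeta]$ and $r = \zeta \otimes G \zeta$. Differentiating $\zeta \cdot G(\tu) \zeta = 0$ in $k$ and in $x$, and using the symmetry of $DG$ and $\nabla \tu$, we get
\[
\frac{G \zeta}{(G \zeta)_1} = (1, - \nabla_k \omega), \qquad \frac{(J \cdot \nabla) \tu}{(G \zeta)_1} = - \nabla_x \omega.
\]
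The vector field in \eqref{e2} is divergence free, and the derivative of $\zeta$ along it is $\nabla_x \omega$. Multiplying \eqref{e2} by $\zeta$ and integrating in $k$, we conclude that
\[
\mathcal{E}(y,0,0) = \Div \int \zeta \otimes (1, - \nabla_k \omega) \, A \dd k - \int A \, \nabla_x \omega \dd k = \int \zeta \, \Sigma \dd k.
\]

To obtain $y_1$, take $\Sigma = 0$ and $A|_{t=0} \geq 0$, positive on an annulus so large that $A > 0$ for $|k| = 1$ throughout $\Omega_T$. By \eqref{e3}, a linear form that is non--negative on all $Y(n)$ and non--positive at $y_1(x)$ vanishes on all $Y(n)$, and hence is zero. Thus $y_1(x) \in \mathcal{C}$.

To obtain $y_2$, fix a non--trivial $\chi \in C^\infty_c(\R^{d-1} \setminus \{0\})$, $\chi \geq 0$. No open piece of the characteristic cone lies in a hyperplane, so the matrix $\mathbb{A}(x) = \int \chi \, \zeta \otimes \zeta \dd k$ is invertible. Take $A|_{t=0} = 0$ and
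$\Sigma = - \chi \, \zeta \cdot \mathbb{A}^{-1} \mathcal{E}(0,0,1)$.
Then $\mathcal{E}(y_2, 0, 1) = 0$.
\end{proof}

We can now complete the proof of Theorem \ref{iT2}. Let $\mathcal{Y}$ be a bounded open neighbourhood of $y_1(\Omega_T)$ with closure in $\mathcal{C}$. The field
\[
z = Z(\tu) + \delta^2 z_1 + 2 H \delta^4 z_2
\]
solves \eqref{C3}, and its velocity is $\tu + O(\delta^2)$. The defect $w$ is a smooth function of the state, it vanishes on $K$, and its differential at $Z(\tu)$ maps $z_i$ to $w_i$. For fixed $H$, Taylor's formula gives
\[
w(z) = \delta^2 (y_1, 0, 0) + \delta^4 \big( 2H (y_2, 0, 1) + w_* \big) + O(\delta^6),
\qquad w_* = \tfrac12 D^2 w(Z(\tu)) [z_1, z_1].
\]
Note that $w_*$ does not depend on $H$. We first fix $H \geq \max \{ H_0, 2 \sup |w_*| \}$ and then take $\delta$ small. By \eqref{s7}, $z(x) \in U_0(x)$ for all $x \in \Omega_T$. Thus $z$ is a subsolution, and Theorem \ref{aT1} applies. The sequence $u^l(\tau, \cdot)$ has infinitely many distinct terms for each $\tau > 0$, so $\uin$ is wild. Together with Proposition \ref{CP1}, this proves Theorem \ref{iT2}.

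Finally, we prove Theorem \ref{iT1}. Suppose $\bar u \in \mathcal{O}$ is supersonic. After a rotation and a translation we have $\bar u \in \cS$ and $D \subset (0,T) \times \R^{d-1}$ for some $T$. Theorem \ref{iT2} with $\tu \equiv \bar u$ and small $\ep$ provides conservative solutions in $D$, with values in $\mathcal{O}$, that have no convergent subsequence.

For the converse we recall the argument of \cite{HWW}. If $\mathcal{O}$ contains no supersonic velocity, it lies in the ball $|u| \leq c(u)$, where $(m(u) - m(v)) \cdot (u - v) > 0$ for $u \neq v$. Let $\mathfrak{y}_x$ be a Young measure generated by solutions of \eqref{i1} with values in $\mathcal{O}$. By the div--curl lemma, this expression has zero integral with respect to $\mathfrak{y}_x \otimes \mathfrak{y}_x$ for a.a. $x$. Hence $\mathfrak{y}_x$ is a Dirac mass, and the convergence is strong. \qed

\section{Concluding remarks}
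\label{cr}

Prescribing boundary values does not restore compactness. Let $D$ be an open ball with closure in the interior of $\Omega_T$. In the proof of Theorem \ref{aT1}, apply Proposition \ref{aP1} to $z^0$ once in $\{ t > 0 \} \setminus \overline{D}$, and then in $D$ with $\nu = 1/l$, each time with an exhausting sequence of compact sets. This gives a non--compact sequence of conservative solutions that all coincide outside $D$.

Compactness also fails for time dependent irrotational flow if $d \geq 3$. The energy flux of a conservative solution equals $\vr u/(\gamma - 1)$ and is divergence free. Take the sequence $(u^l)$ associated with a constant $\tu = \bar u$, and let $s$ denote the physical time. The Galilean transforms
\[
(\vr^l, v^l)(s, x) = \big( \vr(u^l), u^l - \bar u \big)(x + s \bar u)
\]
are uniformly close to a state of rest and have no strongly convergent subsequence. They solve the isentropic Euler system with local energy \emph{equality}, together with
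\[
\Curl v = 0, \qquad \partial_s v + \nabla \Big( \frac{|v|^2}{2} + \frac{\vr^{\gamma - 1}}{\gamma - 1} \Big) = 0.
\]

Our results do not exclude that a particular approximation of three--dimensional transonic flow, such as vanishing viscosity, converges strongly. They show that this cannot be deduced, as in the plane, from uniform bounds and control of the entropy productions alone.

\end{document}
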